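\documentclass[reqno]{amsart}
\usepackage{a4wide,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{bigtheorem*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\bG}{\mathbf G}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
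\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\title[Dual boundary complexes of Betti moduli spaces]{Dual boundary complexes of Betti moduli spaces with arbitrary ranks, monodromies and weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The weak geometric P=W conjecture predicts that a Betti moduli space has a sphere as its dual boundary complex. We prove the piecewise linear form of this prediction for every component of the Betti moduli spaces attached to positive braids. The genus, the punctures, the microlocal ranks, the microlocal monodromy and the stability weights are arbitrary, and neither genericity nor smoothness is assumed. The result applies to all wild $GL_n$-character varieties, ramified or not, and to all multiplicative quiver varieties. The proof is a Euclidean algorithm on colored braids, which makes each component birational to a product of twisted character varieties of closed surfaces.
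\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Nonabelian Hodge theory on a punctured Riemann surface \cite{Sim90,BB04} identifies a moduli space of meromorphic Higgs bundles with a Betti moduli space $\cM_B$. The points of $\cM_B$ are local systems with filtrations and Stokes data at the punctures. According to the geometric P=W conjecture, the sphere at infinity of the Hitchin base can be recovered from the algebraic variety $\cM_B$, as the dual complex $\DD\partial\cM_B$ of the boundary of a compactification. Write $d=\dim\cM_B$.

\begin{conjecture}[{\cite{KNPS15,Sim16}}, weak geometric P=W]\label{conj:weak}
$\DD\partial\cM_B$ has the homotopy type of $S^{d-1}$.
\end{conjecture}

M. Mauri, E. Mazzon and M. Stevenson gave this statement a meaning for singular spaces by using divisorial log terminal (dlt) compactifications. For closed curves they also proposed the following refinement, which makes sense for any $\cM_B$.

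\begin{conjecture}[{\cite[Conj.1.3.1]{MMS22}}]\label{conj:PL}
$\cM_B$ has a dlt log Calabi--Yau compactification, and its dual complex is PL homeomorphic to $S^{d-1}$.
\end{conjecture}

For closed curves and $GL_n$, both conjectures are known. Genus one is treated in \cite{MMS22}, and higher genus, in every degree, by P. Huang and T. Su \cite{HS26b}. With regular singularities, Conjecture \ref{conj:weak} was proved under genericity assumptions by C. Simpson for $SL_2$ on the sphere \cite{Sim16}, and by Su when one monodromy is regular semisimple \cite{Su23}. Huang and Su \cite{HS26a} then proved a form of the full geometric P=W conjecture for reductive groups and conjugacy class closures with generic semisimple parts; they leave the nongeneric case open. Log Calabi--Yau compactifications in the regular singular case are constructed in \cite{AB26,Su26}.

For irregular singularities, our starting point is Su's paper \cite{Su21}. It attaches a Betti moduli space $\cM_L(C,\{p_i\},\{\beta_i^\circ\})$ to a curve $C$, positive braids $\beta_i$ containing half-twists, and a semisimple local system $L$ on the braid closures. The braids need not come from connections. Its main result \cite[Thm.4.7]{Su21} is Conjecture \ref{conj:weak} when $C=\CC P^1$, there is one puncture, $\beta_1=\Delta\beta\Delta$, and $L$ is generic of rank one. We remove all of these restrictions and obtain the stronger Conjecture \ref{conj:PL}.

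\subsection*{Results}
Call a positive braid \emph{admissible} if some power of it contains a half-twist. To a colored admissible braid $\beta$ we attach a smooth affine quasi-Hamiltonian variety $\cA(\beta)$. By a \emph{Betti moduli space} we mean a reduction $\cM_{q,\theta}(X)=\mu^{-1}(q)\git_\theta\bG$ of any fusion $X$ of such varieties, at any central value $q$ and any stability weight $\theta$ (Definition \ref{def:Betti}). By Example \ref{ex:Betti}, this class contains:
\begin{itemize}
\item the spaces $\cM_L(C,\{p_i\},\{\beta_i^\circ\})$ of \cite[Cor.2.16]{Su21}, and their analogues with microlocal monodromy in arbitrary conjugacy class closures;
\item the tame and wild $GL_n$-character varieties of \cite{Boa14,BY15}, with formal monodromy in arbitrary conjugacy class closures, and their versions with weights;
\item the multiplicative quiver varieties of \cite{CBS06,Yam08}.
\end{itemize}

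\begin{bigtheorem*}[Theorem \ref{thm:main}]
Let $M$ be a connected component of a Betti moduli space, and let $d=\dim M$. Then $M$ is normal and has a projective dlt compactification $(\overline M,D)$ with $K_{\overline M}+D\sim0$. The dual complex of every dlt log Calabi--Yau compactification of $M$ is PL homeomorphic to $S^{d-1}$. In particular, $\DD\partial M$ is homotopy equivalent to $S^{d-1}$.
\end{bigtheorem*}

Here $S^{-1}=\varnothing$. Some restriction on the group is necessary: for adjoint symplectic groups the dual complex can be a real projective space \cite[Thm.D]{HS26a}.

The proof in \cite{Su21} rests on a cell decomposition with an open torus. In our generality the torus is replaced by a product of the varieties
\[
\cN_\gamma(r,\zeta)=\Big\{(A_j,B_j)\in GL(r)^{2\gamma}:\prod_{j=1}^\gamma[A_j,B_j]=\zeta\Big\}\git GL(r),\qquad \zeta^r=1.
\]

\begin{theorem}[Theorem \ref{thm:birational}]
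Every component $M$ of a Betti moduli space is birational to a product $\cN$ of varieties $\cN_\gamma(r,\zeta)$, in such a way that $\cO(M)\subset\cO(\cN)$.
\end{theorem}

To prove this, we first use satellites to move the whole problem to $(\CC P^1,\infty)$, where it concerns closed chains of partial flags. We stratify by the relative positions of the flags. If one flag cuts out a proper subspace in a graded piece of another, a unipotent bending allows us to split a component of the link into two components of smaller colors. When no such subspace remains, the stratum fibers in affine spaces over a character stack of a closed surface. A logarithmic volume form shows that the auxiliary affine spaces are all contracted in $M$. Finally, the minimal model program transfers the sphere theorem from $\cN$ to $M$. The closed surface case \cite{MMS22,HS26b} is thus an input to the proof.

Several ingredients have antecedents. The strata with matching graded pieces are those of Deodhar and Mellit \cite{Deo85,Mel19}, as used in \cite{Su21}. Repeated refinement of flags goes back to B\'edard and Lusztig \cite{Lus04}, and the outcome resembles Schofield's birational classification of quiver moduli \cite{Sch01}. The two-form follows Boalch \cite{Boa14} and Mellit \cite{Mel19}, and its relation to $K_2$ follows Fock and Goncharov \cite{FG06}. Lemma \ref{lem:decomposition} is modeled on \cite{CB02}. For multiplicative quiver varieties, local models as in Proposition \ref{prop:local} appear in \cite{KS23}. A different birational comparison, between unramified wild and tame character varieties, is given in \cite{HY25}.

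We do not prove that $\cM_{q,\theta}(X)$ is connected; see \cite{Su21,Shu26} for known cases. Nor do we address the comparison with the Hitchin map in the full geometric P=W conjecture.

\subsection*{Organization}
Section \ref{sec:braids} defines the moduli spaces. Section \ref{sec:local} studies their singularities and volume forms. Section \ref{sec:decomposition} contains the Euclidean algorithm and proves Theorem \ref{thm:birational}. Section \ref{sec:main} recalls dual complexes and proves the main theorem. We work over $\CC$, and moduli spaces and irreducible components carry their reduced structures.

\section{Betti moduli spaces and braids}\label{sec:braids}

\subsection{Chains of flags}
Let $\beta=\sigma_{i_\ell}\cdots\sigma_{i_1}$ be a positive braid word on $n$ strands, read starting from $\sigma_{i_1}$. Each strand has a \emph{color} in $\mathbb Z_{\geq0}$; strands of color zero may be deleted. Let $N=N(\beta)$ be the sum of the colors. Let $|\beta|$ be the sum, over all crossings, of the product of the two colors involved.

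\begin{definition}\label{def:chain}
A \emph{chain} of type $\beta$ in an $N$-dimensional space $V$ is a sequence of flags $F^j=(0=F^j_0\subset\cdots\subset F^j_n=V)$, $0\leq j\leq\ell$, with the following properties. The dimension of $\gr_aF^j$ is the color in position $a$ after $j$ crossings. For $i=i_j$, we have $F^{j-1}_a=F^j_a$ when $a\neq i$, and
\begin{equation}\label{eqn:crossing}
A=F^{j-1}_i/F^j_{i-1}\quad\text{and}\quad A'=F^j_i/F^j_{i-1}\quad\text{are complementary in}\quad E=F^j_{i+1}/F^j_{i-1}.
\end{equation}
\end{definition}

The isomorphisms $A\cong E/A'$ and $E/A\cong A'$ identify graded pieces along the strands. Their composite is the \emph{transport} $\tau:\gr F^0\to\gr F^\ell$. Chains and transport are the linear algebra form of sheaves micro-supported on $\beta$ and of their microlocal monodromy \cite[App.A]{Su21}.

\begin{lemma}\label{lem:reduced}
Suppose that no two strands cross twice. Then a chain is recovered from $F^0$ and $F^\ell$ by sums and intersections. The pairs $(F^0,F^\ell)$ that occur are those with a common splitting $V=\bigoplus V_a$ indexed by the strands, and $\tau$ is the identity on each $V_a$.
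\end{lemma}

\begin{proof}
Suppose $\bigoplus V_a$ splits $F^0,\dots,F^{j-1}$, and the next crossing moves the strand $a'$ below the strand $a$. Replacing $V_{a'}$ by the graph of a map $V_{a'}\to V_a$ gives a splitting of $F^j$. It still splits the earlier flags, in all of which $a$ is below $a'$. So the entire chain has a common splitting. A strand below $a$ at both ends stays below $a$ throughout. Hence each step of $F^j$ is a sum of intersections of steps of $F^0$ and $F^\ell$. Conversely, a splitting defines a chain.
\end{proof}

\subsection{The quasi-Hamiltonian variety of a braid}
From now on the color is constant on each component $c$ of the closure $\beta^\circ$, and is denoted by $r_c$. Choose a starting position $o_c$ on each component, and put $G=GL(N)$, $H=\prod_cGL(r_c)$.

Let $\cA(\beta)$ be the variety of triples $(F^\bullet,g,e)$, where $F^\bullet$ is a chain of type $\beta$ in $\CC^N$, $g\in G$ satisfies $F^\ell=gF^0$, and $e$ consists of a basis of each $\gr_{o_c}F^0$. It is a smooth $G\times H$-variety of dimension $N^2+|\beta|+\dim H$. The \emph{microlocal monodromy} $m=(m_c)\in H$ consists of the first return maps of $g^{-1}\tau$ to the spaces $\gr_{o_c}F^0$.

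For maps into general linear groups, put $\chi(f)=\frac16\tr(f^{-1}df)^3$ and
\[
(f|f')=\tfrac12\tr(f^{-1}df\wedge df'\,f'^{-1}),\qquad (f_1|\cdots|f_k)=\sum_{j=2}^k(f_1\cdots f_{j-1}|f_j).
\]
Let $y_j=f_1\cdots f_j$, $y=y_k$ and $\alpha_j=y_{j-1}(df_j\,f_j^{-1})y_{j-1}^{-1}$. Then
\begin{equation}\label{eqn:bar}
(f_1|\cdots|f_k)=\tfrac12\sum_{i<j}\tr(\alpha_i\wedge\alpha_j),\qquad d(f_1|\cdots|f_k)=\sum_j\chi(f_j)-\chi(y).
\end{equation}
Consider a tangent vector $\delta$ of the form $\delta f_j=\xi_{j-1}f_j-f_j\xi_j$. The values $\alpha_j(\delta)=y_{j-1}\xi_{j-1}y_{j-1}^{-1}-y_j\xi_jy_j^{-1}$ telescope, so
\begin{equation}\label{eqn:gauge}
\iota_\delta(f_1|\cdots|f_k)=\tfrac12\tr(\xi_0\,dy\,y^{-1}+\xi_k\,y^{-1}dy)-\tfrac12\sum_j\tr(\xi_{j-1}\,df_j\,f_j^{-1}+\xi_j\,f_j^{-1}df_j).
\end{equation}

A smooth variety with an invariant two-form $\omega$ and an equivariant group valued map $\mu$ is \emph{quasi-Hamiltonian} if $d\omega=-\chi(\mu)$, $\iota_\xi\omega=\frac12\tr\xi(\mu^{-1}d\mu+d\mu\,\mu^{-1})$ for all $\xi$ in the Lie algebra, and $\ker\omega\cap\ker d\mu=0$. One \emph{fuses} two equal factors of the group by restricting to their diagonal, replacing $(\mu_1,\mu_2)$ by $\mu_1\mu_2$, and adding $(\mu_1|\mu_2)$ to $\omega$. The result is again quasi-Hamiltonian \cite[Thm.6.1]{AMM98}, \cite[\S2]{Boa14}.

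\begin{proposition}\label{prop:qH}
$\cA(\beta)$ is a quasi-Hamiltonian $G\times H$-variety with moment map $(g,m)$.
\end{proposition}

\begin{proof}
Write $\CC^N=\bigoplus V_a$, with one summand for each strand. The order of the strands after $j$ crossings defines a standard flag $F^j_{\rm st}$; let $U_j$ be the unipotent radical of its stabilizer. Let $w$ be the block permutation matrix with $wF^0_{\rm st}=F^\ell_{\rm st}$. Regard $h\in H$ as the block diagonal matrix with blocks $h_c$ in the positions $o_c$ and identity blocks elsewhere. On
\[
\widehat\cA=G\times U_0\times\cdots\times U_\ell\times H\ni(x,u_0,\dots,u_\ell,h)
\]
put $x_{-1}=x$, $x_j=xu_0\cdots u_j$, $F^j=x_jF^j_{\rm st}$ and $g=x_\ell whx^{-1}$, and let $e$ be induced by $x$. This defines a map $\widehat\cA\to\cA(\beta)$ with $m=h^{-1}$.

Conversely, $e$ extends uniquely to a graded basis of $\gr F^0$ in which $\tau^{-1}g$ has the form $wh$. Transport gives graded bases of all $\gr F^j$. A lift to $\widehat\cA$ consists of a frame $x$ inducing the basis of $\gr F^0$, and of frames $x_j$, $0\leq j<\ell$, inducing the bases of both $\gr F^j$ and $\gr F^{j+1}$. So $\widehat\cA\to\cA(\beta)$ is a principal bundle for the unipotent group $\Gamma=U_0\times\prod_{j<\ell}(U_j\cap U_{j+1})$. Define
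\begin{equation}\label{eqn:omega}
\omega=(x|u_0|\cdots|u_\ell|wh|x^{-1}).
\end{equation}
By \eqref{eqn:bar}, $d\omega=-\chi(g)-\chi(m)$.

The groups $G$, $H$ and $\Gamma$ all act by vector fields as in \eqref{eqn:gauge}, where $H$ acts through the same block on all strands of a component. In the sum in \eqref{eqn:gauge}, the terms of $x$ and $x^{-1}$ cancel. The term of $u_j$ vanishes, because the two adjacent $\xi$'s preserve $F^j_{\rm st}$. For $\Gamma$ the term of $wh$ vanishes too, because the adjacent $\xi$'s have zero diagonal blocks. Hence $\omega$ descends to $\cA(\beta)$. For $G$ only the term of $y=g$ remains, and for $H$ only that of $wh$. These are the moment map identities.

Finally, let $\delta$ be a tangent vector of $\widehat\cA$ with $\delta g=\delta h=0$ and $\iota_\delta\omega=0$. Put $\eta_j=\delta x_j\,x_j^{-1}$, and let $\mathfrak n_j$ be the nilradical of the Lie algebra of the stabilizer of $F^j$. Pairing $\delta$ with variations of $u_j$ alone, \eqref{eqn:bar} gives $\eta_{j-1}+\eta_j\in\mathfrak n_j^\perp$. As $\eta_j-\eta_{j-1}\in\mathfrak n_j$, we get $\eta_j\in\mathfrak n_j^\perp$, that is, $\delta F^j=0$. So on $\cA(\beta)$ the vector $\delta$ moves only $e$, and is generated by some $\xi\in\operatorname{Lie}H$ commuting with $h$. Then $0=\iota_\delta\omega=-\tr(\xi h^{-1}dh)$, which forces $\xi=0$.
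\end{proof}

\subsection{The Betti moduli space}
Recall that $\beta$ is admissible if some positive power of $\beta$ has the half-twist $\Delta_n$ as a factor in the positive braid monoid.

\begin{lemma}\label{lem:quiver}
Let $\beta$ be admissible. There is a quiver, whose vertices are the factors of $G\times H$, such that $\cA(\beta)$ is an invariant closed subvariety of its representation space. As the colors vary, the representations so obtained form a class closed under direct sums, subrepresentations and quotients.
\end{lemma}

\begin{proof}
Since $\Delta\sigma_i=\sigma_{n-i}\Delta$, braid moves turn some power $\beta^k$ into a word starting with $\Delta$. Extend a chain periodically, using $g$, to a chain of type $\beta^k$, and perform these moves by Lemma \ref{lem:reduced}. This produces, by sums and intersections, a flag opposite to $F^0$. We obtain a splitting $V=\bigoplus V^0_a$ of $F^0$. The graph construction in the proof of Lemma \ref{lem:reduced} then gives, successively, a common splitting $V=\bigoplus V^j_a$ of $F^{j-1}$ and $F^j$. These splittings depend regularly on the point. They are preserved by every linear map which respects the flags and $g$.

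As arrows, take $g^{\pm1}$, the projections onto all $V^j_a$, and the maps $\CC^{r_c}\rightleftarrows V$ given by $e$. The representations consisting of such data, with an arbitrary choice of the splittings, form a closed subvariety. It maps to $\cA(\beta)$, and our construction is a section, hence a closed embedding.

A subrepresentation or quotient inherits all the splittings, so it inherits a chain. The inclusion or projection respects the flags and $g$, so the inherited splittings are the canonical ones. Direct sums are clear.
\end{proof}

\begin{definition}\label{def:Betti}
Let $X$ be obtained from a product $\cA(\beta_1)\times\cdots\times\cA(\beta_k)$, with all $\beta_i$ admissible, by any sequence of fusions. Let $\bG=\prod_{u\in I}GL(\alpha_u)$ be its group and $\mu$ its moment map. For a central element $q\in(\CC^*)^I$ and $\theta\in\mathbb Z^I$ with $\theta\cdot\alpha=0$, the \emph{Betti moduli space} is the reduced GIT quotient
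\[
\cM_{q,\theta}(X)=\mu^{-1}(q)\git_\theta\bG .
\]
We put $v(\alpha)=\dim X-2\dim\bG$.
\end{definition}

We let $\alpha$ vary with the colors, keeping the words and the fusions fixed; then $v$ is a quadratic form. By Lemma \ref{lem:quiver} and \cite{Kin94}, the points of $\cM_{q,\theta}$ are the direct sums of $\theta$-stable objects, and the summands are unique. Direct sum defines morphisms between these spaces, and $\cM_{q,\theta}$ is projective over the affine variety $\cM_{q,0}$.

\begin{example}\label{ex:Betti}
(1) For the empty word on one strand, $\cA=G\times G$ with $\mu=(g,e^{-1}g^{-1}e)$. Fusing the two factors gives a commutator, that is, a handle.

(2) Reducing $\cA(\sigma_1^4)$ at $g=1$ gives the pairs of linear maps $(a,b)$ with $1+ab$ invertible, with moment map $(1+ba,(1+ab)^{-1})$. Indeed, take $F^0,F^1$ as coordinate subspaces and $F^2,F^3$ as the graphs of $a$ and $-b$. Using one copy for each arrow of a quiver gives the multiplicative quiver varieties. A leg of such arrows, with suitable ranks and scalars, constrains a monodromy to any prescribed conjugacy class closure \cite[\S9]{CB03}, \cite{CBS06}. Nonzero weights on the legs give filtered objects, as in \cite{Yam08}.

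(3) Let $C$ be a curve with punctures $p_i$ and admissible braids $\beta_i$. Fuse the factors $G$ of the $\cA(\beta_i)$ with one copy of (1) for each handle of $C$, reduce at $1$, and attach a leg to each $GL(r_c)$. For $\theta=0$ we obtain the affine moduli space of sheaves on $(C,\{p_i\},\{\beta_i^\circ\})$ with microlocal monodromies in prescribed class closures. For semisimple classes and braids containing half-twists, this is the variety $\cM_L$ of \cite[Cor.2.16]{Su21}.

(4) The braid of an irregular singularity is admissible. Indeed, a power of it is the braid of an unramified singularity. The latter is an iterated cable of positive powers of full twists (cf. \cite[Rem.2.17]{Su21}), so it contains a half-twist. Thus (3) includes all wild $GL_n$-character varieties.
\end{example}

\section{Singularities and volume forms}\label{sec:local}

Fix $\cM=\cM_{q,\theta}(X)$, and write $\mathfrak g=\operatorname{Lie}\bG$ and $v=v(\alpha)$.

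\subsection{Local structure}

\begin{proposition}\label{prop:local}
Let $x\in\mu^{-1}(q)$ be polystable, with stabilizer $K=\prod_iGL(n_i)$. Put $W=\ker d\mu_x/\mathfrak gx$.
\begin{enumerate}
\item $W$ is a symplectic $K$-module of dimension $v+2\dim K$. The completion of $\cM$ at $x$ is that of $(\mu_W^{-1}(0)\git K)_{\rm red}$ at $0$, where $\mu_W$ is the quadratic moment map.
\item $\cM$ is normal, with rational Gorenstein singularities.
\item The locus in $\cM$ with stabilizer conjugate to $K$ is smooth at $x$, of dimension $\dim W^K$, and $\omega$ descends to a symplectic form on it. In particular, the stable locus is smooth of dimension $v+2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) At any point of $\mu^{-1}(q)$ we have $\iota_\xi\omega=\tr(\xi q^{-1}d\mu)$. So $\ker\omega\subset\ker d\mu$, and $\omega$ is nondegenerate there. Moreover $\ker d\mu_x=(\mathfrak gx)^\omega$ and $\operatorname{im}d\mu_x=q\,\mathfrak k^\perp$, where $\mathfrak k=\operatorname{Lie}K$. This proves the first assertion.

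On the formal neighborhood of $x$ put $\nu=\log(q^{-1}\mu)$. There is an invariant two-form $\varpi$ on $\mathfrak g$, vanishing at $0$, such that $\omega-\nu^*\varpi$ is closed and has the ordinary moment map $\nu$ \cite[\S3]{AMM98}. Let $S$ be a Luna slice at $x$. In its completion, the locus $S'=\{\nu\in\mathfrak k\}$ is smooth with tangent space $W$. It is therefore symplectic, with $K$-moment map $\nu$. The equivariant formal Darboux theorem identifies $(S',\nu)$ with the completion of $(W,\mu_W)$. Now take $K$-invariants on the zero locus and apply Luna's theorem.

(2) The tangent space of $\cA(\beta)$ is an iterated extension of $\mathfrak{gl}(V)/\mathfrak p$, $\mathfrak p$, $\operatorname{Lie}H$, and one space of maps between graded pieces for each crossing. Here $\mathfrak p$ is the Lie algebra of the stabilizer of $F^0$. Hence every irreducible summand of $W$ is a summand of some $\Hom(\CC^{n_i},\CC^{n_j})$. As $W$ is symplectic, dual summands have equal multiplicities, and the self-dual ones have even multiplicities. So, up to trivial summands, $W$ is the representation space of a double quiver. An invariant symplectic form on it is unique up to automorphism. Affine quiver varieties are normal \cite[Thm.1.1]{CB03} and have symplectic singularities \cite[Thm.1.2]{BS21}, which are rational Gorenstein \cite[Prop.1.3]{Bea00}. These properties depend only on the completion.

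(3) Near $x$, the locus is the \'etale image of $(S\cap\mu^{-1}(q))^K$, whose completion is that of the symplectic space $W^K$. The form descends because $\omega|_{\mu^{-1}(q)}$ is invariant and horizontal.
\end{proof}

In particular, the connected components of $\cM$ are irreducible.

\subsection{Logarithmic poles}
Let $\KK$ be a function field over $\CC$. Let $\mathcal D\subset\Omega^2_{\KK/\CC}$ be the $\QQ$-span of the forms $d\log a\wedge d\log b$.

\begin{lemma}\label{lem:K2}
The pullback of $\omega$ under any $\KK$-point of $\mu^{-1}(q)$ lies in $\mathcal D$.
\end{lemma}

\begin{proof}
The cocycle $(f|f')$ defines a central extension of $GL_\infty(\KK)$ by $\Omega^2_{\KK/\CC}/\mathcal D$. The cocycle vanishes on the unitriangular group for any ordering of the basis. So the lifts $(e_{ij}(a),0)$ of the elementary matrices satisfy the Steinberg relations. The group $K_2(\KK)$ is generated by commutators of lifts of diagonal matrices \cite[\S9]{Mil71}, and on diagonal matrices the cocycle lies in $\mathcal D$. Hence the extension splits over $SL_\infty(\KK)$. This splitting is unique, since the group is perfect, and so it commutes with conjugation. Together with the zero lift of $GL_1(\KK)$, it splits the extension over $GL_\infty=SL_\infty\rtimes GL_1$.

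We obtain a function $\phi:GL_\infty(\KK)\to\Omega^2_{\KK/\CC}/\mathcal D$, vanishing on elementary matrices and on $GL_1$, such that
\[
(f_1|\cdots|f_k)\equiv\phi(f_1\cdots f_k)-\sum_j\phi(f_j)\pmod{\mathcal D}.
\]
It follows that $\phi$ vanishes on constant matrices and on each $U_j(\KK)$. It is unchanged under multiplication by constant matrices, is additive on block sums, and satisfies $\phi(f^{-1})=-\phi(f)$. Every $\KK$-point of $\cA(\beta)$ lifts to $\widehat\cA$, so \eqref{eqn:omega} gives $\omega\equiv\phi(g)+\sum_c\phi(m_c)$. Products and fusion preserve the congruence $\omega\equiv\sum_u\phi(\mu_u)$. On $\mu^{-1}(q)$ its right side is zero.
\end{proof}

We recall the ramification formula. Let $\Omega$ be a rational top form. If a divisorial valuation $\ord_{P'}$ of a finite extension restricts to $e\cdot\ord_P$, then
\begin{equation}\label{eqn:ramification}
1+\ord_{P'}\Omega=e\,(1+\ord_P\Omega).
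\end{equation}

\begin{proposition}\label{prop:volume}
Let $M$ be a component of $\cM$ of dimension $d$. There is a rational $d$-form $\Omega$ on $M$ such that, for every prime divisor $P$ on a normal birational model,
\begin{equation}\label{eqn:volume}
\ord_P\Omega\ \begin{cases}=0&\text{if $P$ is a divisor of $M$},\\ \geq0&\text{if $P$ has a center in $M$},\\ \geq-1&\text{always}.\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
Take $\Omega=\omega^{d/2}$ on the open stratum of Proposition \ref{prop:local}(3). All strata have even dimension, so the others have codimension at least two. This gives the first line. The second holds because rational Gorenstein singularities are canonical. By Lemma \ref{lem:K2}, over a finite extension of $\CC(M)$ the form $\Omega$ is a combination of forms $d\log a_1\wedge\cdots\wedge d\log a_d$ with constant coefficients. These have at most simple poles, and \eqref{eqn:ramification} gives the third line.
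\end{proof}

\subsection{Stable components}
Call a component \emph{stable} if it contains a stable point.

\begin{lemma}\label{lem:decomposition}
For each component $M$ of $\cM$ there are distinct stable components $M_j$, for various dimension vectors, such that direct sum gives a birational morphism $\prod_j\operatorname{Sym}^{n_j}M_j\to M$. If $n_j>1$, then $\dim M_j\leq2$.
\end{lemma}

\begin{proof}
The space $\cM$ is covered by the images of finitely many products of stable components. One of these products dominates $M$. By uniqueness of stable summands, direct sum maps are quasi-finite, and the induced map from the product of symmetric powers is generically injective. It is therefore birational.

Suppose $n_1>1$ and $\dim M_1=v_1+2>2$. Then $v_1=v(\alpha_1)\geq2$, since the dimension is even. Let $M'$ be the component, with dimension vector $2\alpha_1$, containing the image of $M_1\times M_1$. At a sum of two distinct stable objects we have $\dim W=4v_1+4$, and $K$ acts through a one-dimensional torus. By Proposition \ref{prop:local}(1),
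\[
\dim M'\geq4v_1+2>2v_1+4=2\dim M_1 .
\]
Replacing two factors $M_1$ by $M'$ gives an irreducible subvariety of $\cM$ whose closure contains $M$ and has larger dimension. This is impossible.
\end{proof}

\begin{lemma}\label{lem:affinization}
Let $M$ be a component of $\cM$ of dimension $d>0$, and let $M_0=\Spec\cO(M)$.
\begin{enumerate}
\item $M_0$ is finite over $\cM_{q,0}$, and $M\to M_0$ is projective and birational.
\item No dense open subset of $M_0$ is covered by images of nonconstant morphisms $\mathbb A^1\to M_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Stein factorization, it suffices to show that $\pi:M\to\cM_{q,0}$ is generically finite onto its image. By Lemma \ref{lem:decomposition} and the quasi-finiteness of direct sums for $\theta=0$, we may assume that $M$ is stable. Let $x$ represent a general point of $M$. Let $x_0$ lie in the closed orbit in $\overline{\bG x}$, with data $K,W$ as in Proposition \ref{prop:local} for $\theta=0$. We show that the fiber of $\pi$ through $x$ is both isotropic and symplectic.

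By the Hilbert--Mumford criterion, the preimage of this fiber is covered by countably many sets $\bG\cdot Y_\lambda$. Here $\lambda$ is a one-parameter subgroup of $K$, and $Y_\lambda\subset\mu^{-1}(q)$ consists of the points flowing to $x_0$ under $\lambda$. The $\lambda$-invariant form $\omega$ vanishes on the attracting manifold of $x_0$ in $X$. Being invariant and horizontal on $\mu^{-1}(q)$, it vanishes on $\bG\cdot Y_\lambda$. So the fiber is isotropic.

For $f,f'\in\cO(X)^\bG$, the function $\omega^{-1}(df,df')$ is regular and invariant on $\mu^{-1}(q)$. It therefore takes the same value at $x$ and at $x_0$. At $x_0$, the differentials $df$ span the $K$-invariant covectors that kill $\mathfrak gx_0$, so this bilinear form has rank $\dim W^K$. This is the dimension of the stratum through $x_0$, which is at least $\dim\pi(M)$ because $x$ is general. At $x$, the restrictions of the $df$ to $M$ span the conormal space of the fiber, which has dimension $\dim\pi(M)$. So the conormal space is symplectic, and hence so is the tangent space of the fiber.

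(2) Morphisms $\mathbb A^1\to M_0$ form countably many algebraic families. If the assertion failed, one family of nonconstant morphisms would dominate $M_0$. Cutting down its base gives a dominant map $B\times\mathbb A^1\to M_0$ with $B$ smooth of dimension $d-1$. By (1), \eqref{eqn:ramification} and \eqref{eqn:volume}, the pullback of $\Omega$ is regular and has at most a simple pole along $B\times\{\infty\}$. But a nonzero regular top form on $B\times\mathbb A^1$ has a pole of order at least two there.
\end{proof}

\section{Decomposition of Betti moduli stacks}\label{sec:decomposition}

All stacks below are of finite type, and only their reduced structures matter. Each stack $\fX$ comes with an integer $v(\fX)$, its \emph{virtual dimension}. For $[\mu^{-1}(q)/\bG]$ this is $v(\alpha)$.

\begin{definition}
An \emph{affine fibration} is a finite composition of smooth surjective morphisms whose fibers are affine spaces or classifying stacks of unipotent groups. An affine fibration $\fY\to\fX$ of relative dimension $b\in\mathbb Z$ is \emph{exact} if $v(\fY)=v(\fX)+2b$.
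\end{definition}

Let $\fN_\gamma(r,\zeta)$ be the quotient stack underlying $\cN_\gamma(r,\zeta)$, with virtual dimension $(2\gamma-2)r^2$. A \emph{surface stack} is a finite product of such stacks, with the sum of their virtual dimensions.

Now let $\beta$ be any positive braid word with positive colors; it need not be admissible. A chain is \emph{closed} if $F^\ell=F^0$. Let $\fC(\beta)$ be the stack of closed chains. It is the moduli stack of sheaves on $(\CC P^1,\{\infty\},\{\beta^\circ\})$. For scalars $q=(q_c)$, put
\[
\fC_q(\beta)=\{m_c=q_c\text{ for all }c\}\subset\fC(\beta),\qquad v(\beta)=|\beta|-N^2-\sum_cr_c^2 .
\]
A \emph{stratum} of $\fC(\beta)$ or $\fC_q(\beta)$ is obtained by fixing, for every $j$, the relative position matrix
\[
d^j_{ab}=\dim\gr_a^{F^0}\gr_b^{F^j}V .
\]
Every locally closed union of strata of $\fC_q(\beta)$ is given the virtual dimension $v(\beta)$. A stratum is \emph{balanced} if each $d^j$ has exactly one nonzero entry in every row and column.

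We shall use \emph{satellites}. Let $c$ be a component of $\beta^\circ$, and let $\beta'$ be a colored braid with $N(\beta')=r_c$. Replace each strand of $c$ by a bunch of parallel strands colored like the ends of $\beta'$, and insert $\beta'$ at the start of the bunch in position $o_c$. Apply Lemma \ref{lem:reduced} to each cabled crossing. It shows that a closed chain of the satellite type is the same as a closed chain $F^\bullet$ of type $\beta$, together with a chain of type $\beta'$ in $\gr_{o_c}F^0$ whose last flag is carried to its first by $m_c$. The transports are compatible. The operation preserves $N$ and adds $|\beta'|$ to $|\beta|$. The new relative positions determine the old ones.

\subsection{Balanced strata}\label{subsec:balanced}
Put $V_a=\gr_aF^0$ and $r_a=\dim V_a$. On a balanced stratum, each graded piece of each $F^j$ is canonically one of the $V_a$. Consider a crossing, with $E,A,A'$ as in \eqref{eqn:crossing}. The flag $F^0$ induces a subspace $B\subset E$, with $B\cong V_a$ and $E/B\cong V_{a'}$ for some $a<a'$. Each of $A,A'$ is either equal or complementary to $B$. This leaves three cases.
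\begin{itemize}
\item \emph{Up}: $A=B$. The choices of $A'$ form an affine space of dimension $r_ar_{a'}$.
\item \emph{Down}: $A'=B$. There is no choice.
\item \emph{Stay}: $A$ and $A'$ are both complementary to $B$. Then $r_a=r_{a'}$, and $A'$ is the graph of an arbitrary isomorphism $z:V_{a'}\cong A\to B\cong V_a$.
\end{itemize}
In the first two cases, transport is the identity on $V_a$ and $V_{a'}$. In the third, it consists of $-z:V_{a'}\to V_a$ and $z^{-1}:V_a\to V_{a'}$.

\begin{lemma}\label{lem:balanced}
Every nonempty balanced stratum of $\fC_q(\beta)$ has an exact affine fibration onto a surface stack.
\end{lemma}

\begin{proof}
Let $P=GL(\vec r)\ltimes U$ be the stabilizer of $F^0$, where $GL(\vec r)=\prod_aGL(V_a)$. Let $s_+$, $s_-$ and $s_0$ be the sums of $r_ar_{a'}$ over the ups, the downs and the stays. The weighted number of inversions of $d^j$ is zero for $j=0$ and $j=\ell$, so $s_+=s_-$.

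Let $J=\prod_{\rm stays}\Isom(V_{a'},V_a)$. By the three cases above, the chains that start at $F^0$ and have the given relative positions form a $P$-equivariant tower of affine bundles over $J$, of rank $s_+$. The group $U$ acts trivially on $J$. So the corresponding stratum of $\fC(\beta)$ has an affine fibration onto $[J/GL(\vec r)]$, of relative dimension $b=s_+-\dim U$.

Take one disk for each $V_a$, with boundary oriented by increasing $j$. For each stay, join the disks $a$ and $a'$ by an oriented band at time $j$. Then $[J/GL(\vec r)]$ is the stack of local systems on the resulting surface. By the formulas for transport, its boundary circles are the components $c$, and the boundary monodromies are $\pm m_c$, with fixed signs. Requiring these to be given scalars defines a surface stack $\fN$, for the closed surface obtained by capping the boundary. Counting disks, bands and caps gives $v(\fN)=-\sum_ar_a^2+s_0-\sum_cr_c^2$. Since $|\beta|=2s_++s_0$ and $N^2=\sum_ar_a^2+2\dim U$, we get $v(\beta)=v(\fN)+2b$.
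\end{proof}

\subsection{Unbalanced strata}
The next lemma is the step of the Euclidean algorithm.

\begin{lemma}\label{lem:Euclid}
Let $\fS$ be an unbalanced stratum of $\fC_q(\beta)$. There are a colored braid $\beta'$ with $N(\beta')=N(\beta)$ and with more strands, all of positive color, a locally closed union of strata $\fS'\subset\fC_{q'}(\beta')$, and exact affine fibrations
\[
\fS\longleftarrow\mathfrak T\longrightarrow\fS' .
\]
\end{lemma}

\begin{proof}
Every row and column of every $d^j$ is nonzero. So some column of some $d^j$ has two nonzero entries. That is, the image $E'$ of some $F^0_a\cap F^j_b$ in $E=\gr_bF^j$ is a proper nonzero subspace. Let $c$ be the component passing through $E$, and base its monodromy $m_c$ at $E$.

Fix a pair $(F^0,F^j)$ in position $d^j$, with stabilizer $Q$. Let $Y$ be the variety of closed chains through this pair which have the prescribed relative positions, and the prescribed monodromies on the components other than $c$. Put
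\[
S=\{m_c=q_c\}\subset Y,\qquad S'=\{m_c\in q_c(1+\Hom(E/E',E'))\}\subset Y .
\]
Then $\fS=[S/Q]$. Define $\fS'=[S'/Q]$.

Let $\beta'$ be obtained by replacing $c$ with two parallel copies, of colors $r'=\dim E'$ and $r''=\dim E/E'$. Assign the scalar $q_c$ to both. On $S'$ the monodromy preserves $E'$, so we get a point of $\fC_{q'}(\beta')$. Conversely, a point of $\fC_{q'}(\beta')$ arises in this way if and only if its old relative positions are the $d^i$, and its new subspace of $E$ contains the image of $F^0_a\cap F^j_b$. Both conditions are determined by the new relative positions. So $\fS'$ is a locally closed union of strata of $\fC_{q'}(\beta')$, and $v(\fS')=v(\fS)+2r'r''$.

Let $R\subset Q$ be the normal unipotent subgroup acting trivially on $\gr F^0$, on $E'$, on $E/E'$, and on the other graded pieces of $F^j$. Its action on $E$ gives a homomorphism
\[
R\to1+\Hom(E/E',E'),\qquad u\mapsto\bar u .
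\]
This map is onto. Indeed, choose a bigrading of $V$ splitting both flags, and extend a map $E/E'\to E'$ by zero. The extension preserves $F^j$ and strictly lowers $F^0$. Let $R_0$ be the kernel.

For $u\in R$, \emph{bend} a chain by
\[
u*F^\bullet=(F^0,uF^1,\dots,uF^{j-1},F^j,F^{j+1},\dots,F^\ell).
\]
This is again a closed chain with the same relative positions, because $u$ fixes $F^0$ and $F^j$. The transport from $F^0$ to $F^j$ is composed with the action of $u$ on $\gr F^j$. So $m_c$ becomes $\bar u\,m_c$, and the other monodromies are unchanged. Consequently
\[
R\times S\to S',\qquad (u,F^\bullet)\mapsto u*F^\bullet,
\]
is a $Q$-equivariant principal $R_0$-bundle. Take $\mathfrak T=[(R\times S)/Q]$ with $v(\mathfrak T)=v(\fS)+2\dim R$. Both maps are exact, since $\dim R=\dim R_0+r'r''$.
\end{proof}

\subsection{Reduction to $(\CC P^1,\infty)$}

\begin{proposition}\label{prop:disk}
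For any $X$ and $q$ as in Definition \ref{def:Betti}, there is an exact affine fibration onto $[\mu^{-1}(q)/\bG]$ from a locally closed union of strata of some $\fC_{q'}(\beta)$.
\end{proposition}

\begin{proof}
Let $\fX$ be a smooth stack with finitely many \emph{boundary systems}, that is, vector bundles with automorphisms. A \emph{presentation} of $\fX$ is an affine fibration $\fS\to\fX$, of relative dimension $b$, from a locally closed union of strata $\fS\subset\fC(\beta)$, with two properties. First, the boundary systems pull back to the pairs $(\gr_{o_c}F^0,\pm m_c)$, one for each $c$. Second,
\begin{equation}\label{eqn:presentation}
|\beta|-N(\beta)^2=\dim\fX+2b .
\end{equation}
It suffices to present $[X/\bG]$, with the boundary systems $(\CC^{\alpha_u},\mu_u)$. Indeed, we may then restrict to $\mu=q$ and subtract $\sum_cr_c^2=\dim\bG$ from both sides of \eqref{eqn:presentation}.

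\emph{Adding a band.} Let $a<a'$ be starting positions with the same color $r$. Let $\kappa$ be the shortest positive word which moves the strand $a'$ to just below the strand $a$. Before $\beta$, insert $\kappa$, then $\sigma_a$, then the reverse of $\kappa$. Require that the crossings of $\kappa$ be ups, that $\sigma_a$ be a stay, and that the remaining new crossings be downs. By Section \ref{subsec:balanced}, the inserted chain returns to $F^0$, so the old conditions are still conditions on positions relative to $F^0$. The inserted chains form a tower of affine bundles of rank $|\kappa|$ over $\Isom(V_{a'},V_a)\ni z$. Their transport is $-z$ on $V_{a'}$, $z^{-1}$ on $V_a$, and the identity elsewhere. Replace $\fX$ by its bundle of isomorphisms $z$. Then $|\beta|$, $\dim\fX$ and $b$ increase by $2|\kappa|+r^2$, $r^2$ and $|\kappa|$ respectively. So \eqref{eqn:presentation} is preserved.

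\emph{Step 1.} Let $N_i=N(\beta_i)$. Start with the empty word on $2k$ strands, colored $N_1,N_1,\dots,N_k,N_k$. Its stack of closed chains is $BP$, and $BP\to BGL(\vec r)$ is a presentation with $b=-\dim U$. Add two bands $z_1,z_2$ between the two strands of the $i$-th pair. The monodromies become $-z_2z_1^{-1}$ and $-z_2^{-1}z_1$, which are mutually inverse after identifying the two spaces by $z_1$. We have presented $\prod_i[GL(N_i)/GL(N_i)]$, with the boundary systems $(\CC^{N_i},g_i^{-1})$ and $(\CC^{N_i},g_i)$.

\emph{Step 2.} On the component carrying $g_i^{-1}$, form the satellite with $\beta_i$. This is the base change which adds a chain of type $\beta_i$ whose last flag is $g_i$ times its first. Both sides of \eqref{eqn:presentation} increase by $|\beta_i|$. We have presented $\prod_i[\cA(\beta_i)/(G_i\times H_i)]$, with the boundary systems given by the moment maps.

\emph{Step 3.} On quotient stacks, fusing two factors amounts to adding an isomorphism $z$ between their bundles, and replacing $\mu_1,\mu_2$ by $\mu_1z\mu_2z^{-1}$. Add a band between the two corresponding components. It joins them into one component, whose monodromy is conjugate to $\pm\mu_1z\mu_2z^{-1}$. Doing this for each fusion presents $[X/\bG]$.
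\end{proof}

\subsection{The birational model}
We need some standard facts about closed surfaces.

\begin{lemma}\label{lem:surface}
Let $\fN$ be a nonempty surface stack, with moduli space $\cN$. Then $\cN$ is irreducible and normal, and $\fN\to\cN$ is bijective over a dense open subset. Every irreducible component $Z$ of $\fN$ satisfies $2\dim Z-v(\fN)\geq\dim\cN$. If $\zeta$ has order $e$, then $\cN_1(es,\zeta)\cong\operatorname{Sym}^s((\CC^*)^2)$.
\end{lemma}

\begin{proof}
We may take $\fN=\fN_\gamma(r,\zeta)$. Normality follows from Proposition \ref{prop:local}. For $\gamma=0$ we have $\fN=BGL(r)$, and both sides of the inequality vanish.

For $\gamma\geq2$, the variety $\cN$ is irreducible of dimension $v(\fN)+2$, and its general point is an irreducible representation (see e.g. \cite{HS26b}). The product of commutators takes values in $SL(r)$, so $\dim Z\geq v(\fN)+1$.

Let $\gamma=1$ and $r=es$. The simple solutions of $AB=\zeta BA$ have dimension $e$ and are classified by the scalars $(A^e,B^e)\in(\CC^*)^2$. This identifies $\cN$. Over $s$ distinct points there is a single object, with automorphism group $(\CC^*)^s$. Since $B$ permutes the generalized eigenspaces of $A$ in cycles of length $e$, every solution is induced from a commuting pair $(A,B^e)$ of size $s$. The variety of commuting pairs is irreducible \cite{MT55}. So $\fN$ is irreducible of dimension $2s-s=s$, and equality holds.
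\end{proof}

\begin{theorem}\label{thm:birational}
For every component $M$ of a Betti moduli space, there are a product $\cN$ of varieties $\cN_\gamma(r,\zeta)$ and a birational morphism $\cN\to M_0=\Spec\cO(M)$.
\end{theorem}

\begin{proof}
Suppose first that $M$ is stable, of dimension $d>0$. For an irreducible stack $Z$, write $Z^\nu$ for its normalization and $\CC(Z)$ for its field of rational functions. Say that a stack $\fX$ \emph{carries} $M$ if it has an irreducible component $Z$ and a dominant morphism $f:Z^\nu\to M_0$ such that
\[
2\dim Z-v(\fX)=d\qquad\text{and}\qquad\CC(M)\text{ is algebraically closed in }\CC(Z).
\]

\emph{Step 1: $[\mu^{-1}(q)/\bG]$ carries $M$.} Let $Z$ be the closure of the stable locus over $M$. Then $\dim Z=d-1$, $v=d-2$ and $\CC(Z)=\CC(M)$. By Lemma \ref{lem:affinization}(1), $\cO(M)$ is integral over $\cO(\cM_{q,0})$. So its elements are regular on $Z^\nu$.

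\emph{Step 2: if $\pi:\fY\to\fX$ is an exact affine fibration, then $\fY$ carries $M$ if and only if $\fX$ does.} We may assume that $\pi$ is a single step of the composition. It is smooth and surjective with irreducible fibers. Hence $Z\mapsto Z'=\pi^{-1}(Z)$ is a bijection on components and commutes with normalization. It preserves $2\dim Z-v$, and $\CC(Z)$ is algebraically closed in $\CC(Z')$. So $f$ can be pulled back, and it remains to show that every dominant morphism $f':Z'^\nu\to M_0$ descends to $Z^\nu$.

The points of $Z^\nu$ over which $f'$ is nonconstant form an open set. Suppose it is nonempty. Then the fibers are affine spaces, and through a general point of $Z'^\nu$ there passes a line on which $f'$ is nonconstant. This contradicts Lemma \ref{lem:affinization}(2). So the two pullbacks of $f'$ to the reduced stack $Z'^\nu\times_{Z^\nu}Z'^\nu$ agree, and $f'$ descends.

\emph{Step 3: a surface stack carries $M$.} If a union of strata carries $M$, then so does the stratum containing the generic point of $Z$. By Steps 1 and 2 and Proposition \ref{prop:disk}, some stratum of some $\fC_{q'}(\beta)$ carries $M$. If it is unbalanced, Lemma \ref{lem:Euclid} and Step 2 give another stratum carrying $M$, with the same $N$ and more strands. The number of strands is at most $N$, so we reach a balanced stratum. By Lemma \ref{lem:balanced} and Step 2, a surface stack $\fN$ carries $M$.

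\emph{Step 4: birationality.} Let $Z\subset\fN$ be the component, and let $\cN'\subset\cN$ be its closed image. The group defining $\fN$ is reductive, so $\cO(Z^\nu)$ is finite over $\cO(\cN')$. This ring contains $\cO(M)$. By Lemma \ref{lem:surface},
\[
d\leq\dim\cN'\leq\dim\cN\leq2\dim Z-v(\fN)=d .
\]
Hence $\cN'=\cN$. The same lemma then gives $\CC(Z)=\CC(\cN)$ and $\cO(Z^\nu)=\cO(\cN)$. The field $\CC(\cN)$ is algebraic over $\CC(M)$, and so equals it. Thus $\cN\to M_0$ is birational.

Finally, let $M$ be arbitrary, and let $\prod_j\operatorname{Sym}^{n_j}M_j\to M$ be as in Lemma \ref{lem:decomposition}. Let $\cN_j$ be the product just found for $M_j$, or a point if $\dim M_j=0$. If $n_j>1$, then $\dim\cN_j\leq2$, so $\cN_j$ is a point or $(\CC^*)^2$. In the second case $\operatorname{Sym}^{n_j}\cN_j=\cN_1(n_j,1)$. So $\cN=\prod_j\operatorname{Sym}^{n_j}\cN_j$ has the required form. It is birational to $M$, and $\cO(M)\subset\cO(\cN)$.
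\end{proof}

\section{Dual boundary complexes of Betti moduli spaces}\label{sec:main}

\subsection{Background on dual boundary complexes}
A \emph{dlt compactification} of a normal variety $M$ is a normal projective variety $\overline M\supset M$ whose reduced boundary $D$ is a divisor, such that $(\overline M,D)$ is log canonical and has simple normal crossings at the generic point of every log canonical center. It is \emph{log Calabi--Yau} if $K_{\overline M}+D\sim_\QQ0$. Its dual complex has a $(k-1)$-cell for each component of each intersection of $k$ distinct components of $D$.

The homotopy type of this complex depends only on $M$, and is denoted by $\DD\partial M$. For smooth $M$ it is the usual dual boundary complex. Moreover, crepant birational dlt pairs have PL homeomorphic dual complexes. For both facts see \cite[Thm.3, Prop.11]{dFKX17} and \cite[\S2]{MMS22}. A product of dlt compactifications is dlt, and its dual complex is the join of those of the factors.

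We use the following known case of Conjecture \ref{conj:PL}.

\begin{theorem}[{\cite[Thm.D]{MMS22}, \cite[Thm.1.2]{HS26b}}]\label{thm:closed}
Let $\gamma\geq1$ and $\zeta^r=1$. Then $\cN=\cN_\gamma(r,\zeta)$ has a dlt log Calabi--Yau compactification whose dual complex is PL homeomorphic to $S^{\dim\cN-1}$.
\end{theorem}

For $r=1$ the variety is a torus. For $\gamma=1$ it is a symmetric power of $(\CC^*)^2$, which is the case treated in \cite{MMS22}. The case $\gamma,r\geq2$, for every $\zeta$, is in \cite{HS26b}.

\subsection{The dual boundary complex of the Betti moduli space}

\begin{theorem}\label{thm:main}
Let $M$ be a connected component of $\cM_{q,\theta}(X)$, of dimension $d$. Then $M$ is normal and has a dlt compactification $(\overline M,\overline D)$ with $K_{\overline M}+\overline D\sim0$. The dual complex of every dlt log Calabi--Yau compactification of $M$ is PL homeomorphic to $S^{d-1}$, and $\DD\partial M$ is homotopy equivalent to $S^{d-1}$.
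\end{theorem}

\begin{proof}
Normality is Proposition \ref{prop:local}, and we may assume $d>0$. Let $\Omega$ be as in Proposition \ref{prop:volume}, and let $\cN\to M_0$ be as in Theorem \ref{thm:birational}. Taking products in Theorem \ref{thm:closed} gives a dlt log Calabi--Yau compactification $(\overline\cN,B)$. Its dual complex is a join of PL spheres, hence PL homeomorphic to $S^{d-1}$.

\emph{Step 1: the dual complex.} Every divisor of $\cN$ has a center in $M_0$, hence in $M$. So $\divi_{\overline\cN}\Omega+B$ is effective by \eqref{eqn:volume}. It is $\QQ$-linearly trivial, hence zero. The same argument gives $\divi\Omega=-\overline D$ on any dlt log Calabi--Yau compactification $(\overline M,\overline D)$ of $M$. Both pairs then have the log discrepancies $1+\ord_P\Omega$. They are crepant birational, so their dual complexes are PL homeomorphic. It remains to construct one such compactification of $M$.

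\emph{Step 2: a resolution.} Choose a normal projective compactification of $M_0$ whose boundary is the support of an ample, base point free, effective divisor. Choose a normal projective compactification of $M$ mapping to it, and then a log resolution $Y$, obtained by blowing up over the boundary and the singular locus. Let $H$ be the pullback of that divisor to $Y$. It is big and base point free, and its support $D$ is the complement of the preimage of $M$. Let $F$ be the sum of the exceptional divisors not in $D$. We may assume that $D+F$ has simple normal crossings. There is a divisor $L$ on $Y$ such that $L|_{Y\setminus D}$ is the pullback of an ample Cartier divisor $L_M$ on $M$, and $L-F'$ is ample for some effective $F'$ supported on $F$.

By \eqref{eqn:volume}, the divisor $E=\divi_Y\Omega+D\sim K_Y+D$ is effective and supported in $D+F$. Put $Y^\circ=Y\setminus(\Supp E\cup F)$. If $\ord_P\Omega=-1$, then the center of $P$ on $Y$ is a stratum of the polar divisor of $\Omega$. By the normal crossing condition, its generic point lies in $Y^\circ$.

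A section of $k(K_Y+D)$ is a pluricanonical form. It has order at least $-k$ along every divisor, and order at least $0$ along every divisor with a center in $M$. So it is also a section of $k(K_{\overline\cN}+B)\sim0$. Therefore $\kappa(K_Y+D)=0$.

\emph{Step 3: a minimal model.} For general $H'\in|H|$ and small rational $\epsilon>0$, put $\Theta=D-\epsilon H+\epsilon H'$. The pair $(Y,\Theta)$ is klt, $\Theta$ is big, and $K_Y+\Theta\sim_\QQ E$. By \cite{BCHM10}, a minimal model program with scaling ends with a $\QQ$-factorial model $Y\dashrightarrow Y_1$ on which $E_1$ is semiample. Here subscripts denote pushforwards. Since $\kappa(E_1)=0$, we have $E_1=0$, and so $\divi_{Y_1}\Omega=-D_1$. Every step contracts only curves on which the transform of $E$ is negative. So $Y\setminus\Supp E$ embeds in $Y_1$. In particular no divisor of $M$ is contracted, and
\begin{equation}\label{eqn:sections}
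H^0(Y_1\setminus D_1,kL_1)=H^0(M,kL_M)\qquad(k\geq0).
\end{equation}
The pair $(Y_1,\Theta_1)$ is klt and Calabi--Yau with big boundary. Hence $Y_1$ is a Mori dream space \cite[Cor.1.3.2]{BCHM10}.

\emph{Step 4: recovering $M$.} The chamber decomposition of $Y_1$ is finite \cite{HK00}. So the ample model $\overline M$ of the big divisor $L_1+tH_1$ is independent of $t\gg0$. The map $Y_1\dashrightarrow\overline M$ is a birational contraction; denote pushforwards by bars. Then $\divi\Omega=-\overline D$.

The divisor $\overline H$ is $\QQ$-Cartier and nef, hence semiample. So $\overline M\setminus\overline D$ is projective over an affine variety, and $\overline L$ is ample on it. Its section ring is obtained by taking the union over $t$ of the spaces $H^0(Y_1,k(L_1+tH_1))$. By \eqref{eqn:sections} this is the section ring of $L_M$. Thus $\overline M\setminus\overline D=M$.

On $Y^\circ$, the divisor $L_1+tH_1$ agrees with the ample divisor $L-F'+tH$, and sections of multiples of the latter give sections of multiples of the former. So $Y^\circ\to\overline M$ is an injective birational morphism, hence an open immersion. By \eqref{eqn:volume} the pair $(\overline M,\overline D)$ is log canonical. By Step 2 the generic points of its log canonical centers lie in $Y^\circ$, where it has simple normal crossings. It is therefore dlt, and the proof is complete.
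\end{proof}

\begin{remark}
Consider the spaces of \cite[Thm.4.7]{Su21}, now with arbitrary rank one $L$. Their stacks are already of the form $\fC_q(\Delta\beta\Delta)$ with all colors equal to one, and so Proposition \ref{prop:disk} is not needed. All strata are balanced, and the stable summands in Lemma \ref{lem:decomposition} live on disjoint sets of link components. Hence $\cN=(\CC^*)^d$. For these spaces Theorem \ref{thm:main} uses only the torus case of Theorem \ref{thm:closed}.
\end{remark}

\end{document}
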